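\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{Entire graphs with vanishing $\sigma_{k}$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\geq2$ and $n\geq k+7$, we construct graphs over all of $\R^{n}$ that are elliptic solutions of the curvature equation
\[
\sigma_{k}(\kappa_1,\dots,\kappa_n)=0 .
\]
In particular, Bernstein's theorem fails for the scalar curvature when $n\geq9$.
\end{abstract}

\maketitle

\section{Introduction}

Write $A$ for the second fundamental form of the graph of a function on $\R^n$. Our result is this.

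\begin{theorem}\label{main}
For $k\geq2$ and
\[
n\geq k+7,
\]
there is a real analytic function of polynomial growth on $\R^{n}$ whose graph is an elliptic solution of
\begin{equation}
\sigma_{k}(A)=0. \label{eq}
\end{equation}
\end{theorem}

\begin{corollary}\label{scalar}
For every $n\geq9$, there is an entire graph over $\R^{n}$ which has zero scalar curvature and is nowhere flat.
\end{corollary}

Elliptic means that the matrix $\partial\sigma_k/\partial A_{ij}$ is positive definite everywhere. This excludes the trivial solutions, such as functions of $k-1$ variables, for which $A$ has rank less than $k$; see Hounie and Leite \cite{HL}.

When $k=1$, (\ref{eq}) is the minimal surface equation. Its entire solutions are affine for $n\leq7$, by work that ends with Simons \cite{Simons}, and Bombieri, De Giorgi and Giusti \cite{BDG} found counterexamples for $n\geq8$. When $k=2$, (\ref{eq}) says that the scalar curvature vanishes, and the Bernstein problem asks whether an entire solution has to be flat. Alencar, do Carmo and Elbert \cite{ACE} raised questions of this type for stable hypersurfaces. Alencar, Santos and Zhou \cite{ASZ} showed that if an entire graph has constant nonnegative scalar curvature, then the constant is zero. For $n=3$, Silva Neto \cite{SN} and Alencar, do Carmo and Silva Neto \cite{ACS} excluded entire solutions satisfying lower bounds on $|\det A|$. We know of no earlier non-flat entire solution in any dimension.

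More is known about cones with zero scalar curvature. Barbosa and do Carmo \cite{BC} proved the analogue of Simons' theorem: elliptic cones with smooth link in $\R^n$ are unstable if $n\leq8$, and there are stable ones if $n\geq9$. Sato and de Souza Neto \cite{SS} found complete stable doubly rotational hypersurfaces with zero scalar curvature in $\R^n$, $n\geq 9$. These are not graphs. Corollary \ref{scalar} thus starts in the first dimension where such a stable cone is available. The proof also gives the following.

\begin{theorem}\label{fol}
For $n=k+7$ there is a function $w\in C^1(\R^n)$, homogeneous of degree three and without critical points other than the origin, whose level sets are smooth solutions of (\ref{eq}) away from the origin. Its zero set is a quadratic cone. The graph of Theorem \ref{main} is asymptotic to the cylinder over this cone, in the sense that $w=o(|X|^3)$ as the point $X$ of the graph tends to infinity.
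\end{theorem}

We start from an idea of Warren \cite{W}. He solved $\sigma_k(D^2u)=1$ by functions $r^2e^t+h(t)$, quadratic in a radial variable $r$, and observed that a count of minors makes the unwanted term cancel in one special dimension. We apply the same count to the level sets of $r^2t+h(t)$, and of the function with the roles of $r$ and $t$ exchanged. Here the cancellation takes place when $n=k+7$. It leaves a remainder with a sign, and this is enough to produce $w$. To pass from $w$ to a graph we follow the plan of Simon \cite{Simon} for minimal graphs, which is to solve Dirichlet problems with large data and rescale. Measuring the distance to a cylindrical cone by a foliation is an idea used by Sz\'ekelyhidi \cite{Sz}. The regularity theory of area minimizers is not available for (\ref{eq}), which is fully nonlinear and degenerate. We replace it by maximum principles and Savin's theorem \cite{Savin}.

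We do not claim that the bound $k+7$ is optimal. In particular, we do not decide the Bernstein problem for the scalar curvature when $n\leq8$.

\section{Proof}

It is enough to treat
\[
n=k+7,
\]
since adding variables on which the function does not depend only adds zero principal curvatures. We write
\[
\xi=(x,y)\in\R^{k+3}\times\R^{4},\qquad r=|x|,\quad t=|y|,\quad\rho=|\xi|,\quad \omega=\frac{r^2}{t^2},\quad s=\frac{r^2}{\rho^2},
\]
and $z$ for the height in $\R^{n+1}$. A function of $r$ and $t$ is called invariant. The second fundamental form of a level set of a function $G$ is the restriction of $D^2G/|DG|$ to the tangent space. For the graph of $u$ we take $G=u-z$.

\step{Step 1. The ansatz.}
Let $v$ be invariant, with $v_r>0>v_t$. Its level sets have the principal curvatures
\[
\lambda=\frac{v_r}{r|Dv|}\quad(k+2\text{ times}),\qquad-\mu=\frac{v_t}{t|Dv|}\quad(3\text{ times}),
\]
and the curvature $\kappa$ of the profile curve. Put $\ell=\mu/\lambda$, and let a dot denote $t\,d/dt$ along the profile. If the profile is $r^2=g(t)$, then $g'=2t\ell$, so
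\begin{equation}
\dot\omega=2(\ell-\omega),\qquad
\frac{\kappa}{\lambda}=\frac{g'^2-2gg''}{4g+g'^2}=\frac{\ell(\ell-\omega)-\omega\dot\ell}{\omega+\ell^2}. \label{profile}
\end{equation}
Separating the minors that contain the profile direction from the others,
\begin{equation}
\frac{\sigma_k}{\lambda^k}=E_k(\ell)+\frac\kappa\lambda\,E_{k-1}(\ell),\qquad\text{where}\quad
\sum_jE_j(\ell)\tau^j=(1+\tau)^{k+2}(1-\ell\tau)^3. \label{count}
\end{equation}
We have
\begin{equation}
(1+\ell)E_k'=kE_k-6E_{k-1},\qquad\ell E_{k-1}'=E_k'+3E_{k-1}. \label{ids}
\end{equation}
The first identity is the difference of Euler's identity and $\sum_i\partial_i\sigma_k=(n-k-1)\sigma_{k-1}$, in $n-2$ variables. The second comes from differentiating the generating function in $\ell$. Explicitly,
\[
E_k=\binom{k+2}{2}\left(1-k\ell+\frac{k(k-1)}4\ell^2-\frac{k(k-1)(k-2)}{60}\ell^3\right).
\]
The roots of $E_k$ are real, because $\sigma_k$ is hyperbolic, and positive, because the signs alternate. They are simple, since at a double root the solution $(E_k,E_{k-1})$ of the linear system (\ref{ids}) would vanish. Call them $a=a_1<a_2<\cdots$. From $\sum a_i^{-1}=k$ and $\sum a_i^{-2}=k(k+1)/2$ we get
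\begin{equation}
\frac1k\leq a\leq\frac2{k+1}. \label{abound}
\end{equation}

Let $Q=E_k/E_{k-1}$. The first identity in (\ref{ids}) reads
\begin{equation}
\frac6Q=\frac{1+\ell}{a-\ell}+S(\ell),\qquad S(\ell)=k+\sum_{i\geq2}\frac{1+\ell}{a_i-\ell}. \label{Q}
\end{equation}
So the first positive zero $b$ of $E_{k-1}$ lies in $(a,a_2)$. On $[0,b)$ the function $S$ increases, $Q'<0$, and $Q$ falls from a positive value to $-\infty$. Also $(a-\ell)E_k>0$ there, except at $\ell=a$. Differentiating the first identity in (\ref{ids}) and using both of them at $\ell=a$ gives $(1+a)E_k''(a)/E_k'(a)=k+2-3/a$. Hence
\begin{equation}
Q'(a)=-\frac6{1+a},\qquad S(a)=k-\frac{(1+a)E_k''(a)}{2E_k'(a)}=\frac{3+(k-2)a}{2a}. \label{Sa}
\end{equation}
The cone $\mathcal C=\{r^2=at^2\}$ has $\ell=a$ and $\kappa=0$, so it solves (\ref{eq}).

Now take the two functions
\[
v_1=r^2t-at^3,\qquad v_2=r^3-art^2,
\]
each of which is quadratic in one of the radii.

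\begin{lemma}\label{ansatz}
The level sets of $v_1$ have $\sigma_k<0$ where $0\leq\omega<a$ and $\ell<b$. The level sets of $v_2$ have $\sigma_k>0$ where $a<\omega\leq\infty$.
\end{lemma}

\begin{proof}
For $v_1$ we have $\ell=(3a-\omega)/2\in(a,3a/2]$, and (\ref{profile}) gives
\[
\frac\kappa\lambda=\frac{3(\ell-a)(3a-\ell)}{\ell^2-2\ell+3a}.
\]
By (\ref{count}) and (\ref{Q}),
\[
(\ell^2-2\ell+3a)\frac{\sigma_k}{\lambda^k}=\frac{E_k}6\Big[6(\ell^2-2\ell+3a)-3(3a-\ell)\big(1+\ell+(a-\ell)S\big)\Big].
\]
The number $6$ here is $n-k-1$, so at $\ell=a$ the bracket equals $(n-k-7)a(1+a)$. Our choice of dimension makes it vanish, and the right side becomes
\[
\tfrac12(a-\ell)E_k\,\big[3(1-\ell)-(3a-\ell)S(\ell)\big].
\]
Replacing $S(\ell)$ by $S(a)$ increases the last bracket and makes it affine in $\ell$. By (\ref{Sa}) its values at $a$ and $3a/2$ are then $-(k+1)a$ and $\frac34(1-(k+4)a)$. Both are negative by (\ref{abound}).

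For $v_2$ we have $\ell=2a\omega/(3\omega-a)\in[2a/3,a)$ and
\[
\frac\kappa\lambda=\frac{3\ell(\ell-a)(3\ell-a)}{a(a-2a\ell+3\ell^2)}.
\]
The same cancellation gives
\[
a(a-2a\ell+3\ell^2)\frac{\sigma_k}{\lambda^k}=\tfrac12\ell(a-\ell)E_k\left[\frac{2a}\ell+3-3a-(3\ell-a)\big(S(\ell)-1\big)\right].
\]
This bracket decreases on $[2a/3,a]$, and at $a$ it equals $2-(k-1)a>0$.
\end{proof}

\step{Step 2. The foliation.}
On $[0,1]\times(0,b)$ let $J=(1-s)\ell-s$, which has the sign of $\ell-\omega$, and consider the vector field
\[
P_1=2s(1-s)J,\qquad P_2=\ell J+\big(s+(1-s)\ell^2\big)Q(\ell).
\]
If the level sets of $v$ have $\ell=\Lambda(s)$, then (\ref{profile}) and (\ref{count}) give
\begin{equation}
\frac{\sigma_k}{\lambda^k}=\frac{E_{k-1}(\Lambda)}{s+(1-s)\Lambda^2}\,\mathcal D[\Lambda],\qquad
\mathcal D[\Lambda]=P_2(s,\Lambda)-P_1(s,\Lambda)\Lambda'. \label{D}
\end{equation}
Note that $\mathcal D[\Lambda]$ is the derivative of $\ell-\Lambda(s)$ along $P$.

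The field has three zeros. Two are $(0,\ell_0)$ and $(1,\ell_1)$, where $Q(\ell_0)=-1$ and $Q(\ell_1)=\ell_1$. At both of them $\partial_sP_1>0$, $\partial_\ell P_1=0$ and $\partial_\ell P_2<0$, so they are saddles whose unstable curves are smooth graphs over $s$. The third is $(s_*,a)$, with $s_*=a/(1+a)$. In the coordinates $(\omega,\ell)$, the linearization there is, by (\ref{Sa}),
\[
s_*\begin{pmatrix}-2&2\\-1&-5\end{pmatrix}.
\]
This is a node, with eigenvalues $-3s_*$ and $-4s_*$ and eigendirections of slope $-1/2$ and $-1$.

By Lemma \ref{ansatz} at $\omega=0$ and $\omega=\infty$, we have $2a/3<\ell_1<a<\ell_0<3a/2$. (If $3a/2\geq b$, the last inequality is trivial.) Fix $b'\in(\ell_0,b)$. The unstable curves start in the regions
\[
\left\{\omega<a,\ a<\ell<\min\Big(b',\frac{3a-\omega}2\Big)\right\},\qquad
\left\{\omega>a,\ \frac{2a\omega}{3\omega-a}<\ell<a\right\}.
\]
They cannot leave them. Indeed, $P_2=aJ$ on $\ell=a$, and $P_2<0$ on $\ell=b'$, while on the two remaining sides $P$ points inward by Lemma \ref{ansatz} and (\ref{D}). In both regions $s$ moves monotonically toward $s_*$, so both orbits tend to the node. They do so from opposite sides, and not in the direction of slope $-1$. The eigenvalues are not resonant, so by Poincar\'e's theorem the field is linear in suitable analytic coordinates. In these the orbits have the form $\zeta_2=c_\pm|\zeta_1|^{4/3}$. Together they therefore form the graph of a function
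\[
\Lambda_0\in C^{1,1/3}[0,1],\qquad\mathcal D[\Lambda_0]=0,
\]
which is smooth except at $s_*$, and has slope $-1/2$ there as a function of $\omega$.

Let $\Lambda$ be close to $\Lambda_0$ in $C^{1,1/4}$. Then $J(s)=J(s,\Lambda(s))$ has a single zero $s_0$, and $J'(s_0)<0$. Put
\[
m=-\frac{2J'(s_0)}{1+\Lambda(s_0)},\qquad
\Phi(s)=(s-s_0)\exp\int_{s_0}^s\left(-\frac{m(1+\Lambda(\tau))}{2J(\tau)}-\frac1{\tau-s_0}\right)d\tau .
\]
The integrand is $O(|\tau-s_0|^{-3/4})$. So $\Phi\in C^1$, $\Phi'(s_0)=1$, $2J\Phi'=-m(1+\Lambda)\Phi$ and $\Phi'>0$. The function $v=\rho^m\Phi(s)$ satisfies
\[
\frac{v_r}r=\frac{2\rho^{m-2}\Phi'}{1+\Lambda}>0,\qquad-\frac{v_t}t=\Lambda\,\frac{v_r}r ,
\]
so (\ref{D}) applies to it. For $\Lambda=\Lambda_0$ we find $m=3$, and we call this function $w$. From now on $\Phi$ denotes its angular part. The function $w$ is smooth off $\mathcal C=\{w=0\}$, and this proves the first two assertions of Theorem \ref{fol}. In a fixed annulus the level sets of $w$ have uniform $C^\infty$ bounds, because near $\mathcal C$ their profiles solve a regular ordinary differential equation.

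\begin{lemma}\label{strict}
For each $\eta>0$ there are functions $w^+$ and $w^-$, homogeneous of degrees in $(2,4)$, smooth and without critical points away from the origin, and changing sign, such that $|w^\pm-w|\leq\eta$ in $B_1$ and the level sets of $w^\pm$ have $\lambda>0$, $0<\ell<b$ and $\pm\sigma_k>0$.
\end{lemma}

\begin{proof}
The derivative of $\mathcal D$ at $\Lambda_0$ in the direction $\zeta=e^{-K(s-s_*)^2}$ is
\[
\big(q(s)-2K(s_*-s)P_1\big)\zeta,\qquad q=\partial_\ell P_2-\Lambda_0'\,\partial_\ell P_1 .
\]
The continuous function $q$ is negative at $0$ and $1$, and $q(s_*)=-4s_*$. At all other points $(s_*-s)P_1>0$. So the derivative is negative on $[0,1]$ for large $K$, and $\pm\mathcal D[\Lambda_0\mp\delta\zeta]>0$ for small $\delta>0$. This persists for smooth functions $\Lambda$ close to $\Lambda_0\mp\delta\zeta$ in $C^{1,1/4}$. The associated functions $v$ tend to $w$ uniformly in $B_1$ as $\Lambda\to\Lambda_0$ in $C^{1,1/4}$.
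\end{proof}

\step{Step 3. The Dirichlet problem.}
Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$, which is the component of $\{\sigma_k>0\}$ containing the identity. For a symmetric $n\times n$ matrix $A$, let $f(A)$ be the least root of $\tau\mapsto\sigma_k(A-\tau I)$, and let $H$ be the trace of $A$. By G\aa rding's theory \cite{G}, $f$ is concave, nondecreasing and homogeneous of degree one, $f\leq H/n$, and $B=A-f(A)I\in\partial\Gamma_k$. We need two observations.

First, \emph{if $B$ has rank at least $k$, then $f$ is smooth near $A$, and its derivative is a positive definite multiple of $\partial\sigma_k/\partial B_{ij}$} (compare \cite{HL}). Otherwise, after deleting one eigenvalue of $B$, both $\sigma_{k-1}$ and $\sigma_k$ of the others would vanish. For real numbers this forces all but $k-2$ of them to be zero.

Second, \emph{on the vertical cylinder over a level set with $\lambda>0$ and $0<\ell<b$, the functions $f$ and $\sigma_k$ have the same sign.} We argue by deformation, as in \cite{W}. The curvatures other than $\kappa$ lie in $\Gamma_{k-1}$, as one sees by letting $\ell$ decrease to $0$. So for large $\kappa$ the matrix is in $\Gamma_k$, and as $\kappa$ decreases it stays there exactly until $\sigma_k=0$. In particular, $f=0$ on the cylinders over the level sets of $w$, and $\pm f\geq c/\rho$ for $w^\pm$.

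In the spirit of Trudinger \cite{T}, we regularize the equation:
\begin{equation}
F_\theta(A)=\theta f(A)+(1-\theta)H=0,\qquad0\leq\theta<1. \label{theta}
\end{equation}
For the graph $\Sigma$ of a smooth invariant function $u$, put $W=\sqrt{1+|Du|^2}$ and write the upward normal as
\[
\nu=(-\lambda x,\ \mu y,\ 1/W).
\]
Again $\lambda$ and $-\mu$ are principal curvatures of multiplicities at least $k+2$ and $3$. By a \emph{$\theta$-solution} on a ball about the origin we mean an invariant solution of (\ref{theta}) that is smooth and has $\lambda,\mu>0$ on the closed ball. It is strictly increasing in $s$ on each sphere $\{\rho=\text{const}\}$.

Equation (\ref{theta}) gives $f\leq0\leq H$. So wherever $\lambda>0$, the matrix $B$ has rank at least $k+2$, and $F_\theta$ is smooth. Since $\sigma_2(B)\geq0$, we also have $|B|\leq H-nf$, and so
\begin{equation}
\theta|A|\leq CH. \label{AH}
\end{equation}

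\begin{lemma}\label{max}
Let $u$ be a smooth invariant solution of (\ref{theta}) on a closed ball, with $\lambda,\mu>0$ on the boundary. Assume that $\theta=0$ or that $\lambda>0$ everywhere. Then $\lambda$ and $\mu$ attain their minima, and $W$ and $HW$ their maxima, on the boundary.
\end{lemma}

\begin{proof}
Let $F^{ij}$ be the derivative of $F_\theta$, and on $\Sigma$ put $L=F^{ij}\nabla_i\nabla_j$ and $V=F^{ij}A_{il}A_{lj}\geq0$. By homogeneity $F^{ij}A_{ij}=0$. The Codazzi equations, Simons' identity and concavity give
\[
LX=0,\qquad L\nu=-V\nu,\qquad LH=-F^{ij,pq}\nabla_lA_{ij}\nabla_lA_{pq}-VH\geq-VH,
\]
where $X$ is the position vector. Thus $1/W$ is a positive solution of $(L+V)(1/W)=0$, and the claims on $W$ and $HW$ follow. The quotient $u_{x_1}=\lambda x_1W$ of two solutions obeys the maximum principle, so $\lambda x_1\geq0$ on the half ball $x_1>0$. Let $c$ be the minimum of $\lambda$ on the sphere. On the half ball $L\big((\lambda-c)x_1\big)=-V\lambda x_1\leq0$, and therefore $\lambda\geq c$. The same argument applies to $\mu y_1$.
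\end{proof}

We use two standard estimates. By Krylov's estimate \cite[Theorem 9.31]{GT}, a solution of a uniformly elliptic equation $c^{ij}u_{ij}=0$ in a ball, with smooth boundary data, differs from its tangent plane at a boundary point $\xi_0$ by at most $C|\xi-\xi_0|^{1+\beta}$. Here $C$ and $\beta>0$ depend only on the dimension, the ellipticity and the data. By Safonov \cite{Saf}, for a uniformly elliptic equation $\min_\alpha c_\alpha^{ij}(\xi)u_{ij}=0$ with uniformly Lipschitz coefficients, a $C^{2,\beta}$ norm of $u$ is locally bounded, up to the boundary, in terms of $\sup|u|$ and the $C^3$ norms of the boundary and the data. Since $f$ is a minimum of linear functions, (\ref{theta}) has both forms, and in the second the coefficients are smooth functions of $Du$.

\begin{lemma}\label{dir}
For $j\geq1$ and $0\leq\theta<1$ there is a $\theta$-solution on $B_1$ with boundary values $j(r^2-at^2)$. It satisfies $|Du|\leq4j$.
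\end{lemma}

\begin{proof}
The convex function $j((1+a)r^2-a)$ and the concave function $j(1-(1+a)t^2)$ have these boundary values. Any solution $u\in C^2(\bar B_1)$ lies between them, and by the Hopf lemma
\[
Du=2j(1+a)\big(\tau x,-(1-\tau)y\big)\quad\text{on }\partial B_1,
\]
where $\tau$ is a continuous function with $0<\tau<1$. So $\lambda,\mu>0$ and $|Du|\leq4j$ on $\partial B_1$. For a $\theta$-solution the gradient bound extends to $B_1$ by Lemma \ref{max}.

We use the continuity method. For $\theta=0$ the solution of the minimal surface equation is a $0$-solution, by Lemma \ref{max}. The linearized equation has no term of order zero, so the set of good $\theta$ is open. Let $\theta$ range over a compact subset of $(0,1)$. Then (\ref{theta}) is uniformly elliptic. Put $M=\max|D^2u|$. By (\ref{AH}) and Lemma \ref{max}, there is a boundary point $\xi_0$ with $|D^2u(\xi_0)|\geq cM$. Let $l$ be the affine function tangent to $u$ there, and
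\[
\tilde u(\xi)=M\,(u-l)(\xi_0+\xi/M).
\]
On the part of its domain in $B_1$ we have $|\tilde u|\leq CM^{-\beta}$ by Krylov's estimate. Since $|D^2\tilde u|\leq1$, Safonov's estimate bounds $\tilde u$ in $C^{2,\beta}$ near the origin. By interpolation $D^2\tilde u(0)$ is small if $M$ is large. As $|D^2\tilde u(0)|\geq c$, it follows that $M$ is bounded, and then so is $\|u\|_{C^{2,\beta}}$. A limit of such solutions has $\lambda,\mu>0$ on the boundary, hence everywhere, because the conclusion of Lemma \ref{max} passes to the limit. It is then smooth by Schauder theory. So the set of good $\theta$ is closed in $[0,1)$.
\end{proof}

\step{Step 4. Comparison with the foliation.}
We regard $w$ also as a function on $\R^{n+1}$ that does not depend on $z$.

\begin{lemma}\label{comp}
For each $\eta\in(0,1)$ there is $T$ such that the following holds for every $h\in\R$ and every $\theta$-solution $u$ on $B_1$ with $1-\theta\leq1/T$.

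(i) If $u\geq T$ on $\partial B_1\cap\{w\geq h\}$, then $u>0$ on $\bar B_1\cap\{w\geq h+4\eta\}$.

(ii) If $u\leq-T$ on $\partial B_1\cap\{w\leq h\}$, then $u<0$ on $\bar B_1\cap\{w\leq h-4\eta\}$.
\end{lemma}

\begin{proof}
We prove (i); for (ii) use $w^-$ in the same way. We may assume that $|h|\leq\max_{\bar B_1}|w|+4$. Take $w^+$ from Lemma \ref{strict}, of degree $m$. Choose a smooth $\chi$ on $(-\infty,1]$ with $\chi'>0$,
\[
\chi(-\infty)^5=h+\eta,\qquad\chi(0)^5=h+2\eta,\qquad\chi(1)^5>\max_{\bar B_1}w^+,
\]
and with $C^2$ norm bounded in terms of $\eta$. On $U=\bar B_1\cap\{w^+>h+\eta\}$ let $\underline u$ be the continuous function whose graph is
\[
G=w^+(\xi)-\chi(z/T)^5=0 .
\]
It is positive where $w\geq h+4\eta$, so it suffices to show that $\underline u\leq u$.

We have $\underline u\leq T\leq u$ on $U\cap\partial B_1$, and $\underline u\to-\infty$ as $w^+\to h+\eta$. If $\underline u-u$ were somewhere positive, it would therefore have an interior maximum. This cannot occur where $w^+=0$, the origin included, because there $\underline u$ rises with infinite slope in some direction. Elsewhere $\underline u$ is smooth. On its graph $|\chi|\leq C\rho^{m/5}$, and since $m<5$,
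\[
|G_z|\leq C\rho^{m-1}/T,\qquad|G_{zz}|\leq C\rho^{m-2}/T^2 .
\]
As $|Dw^+|\geq c\rho^{m-1}$, the curvatures of the graph differ by $O(1/(T\rho))$ from those of the cylinder over the level set of $w^+$. So $F_\theta\geq(c-C/T)/\rho>0$ on the graph of $\underline u$ for large $T$, and there is no interior maximum.
\end{proof}

Savin's theorem \cite{Savin} says the following. Let an operator $\mathcal F(D^2g,Dg,g,\xi)$ be degenerate elliptic, vanish at $g=0$, and be uniformly elliptic and of class $C^2$ in a neighborhood of the jets of $g=0$. Then a solution in $B_1$ with small enough supremum is as small as we wish in $C^{2,\beta}(B_{1/2})$. The threshold depends on the operator only through that neighborhood and the bounds there.

\begin{lemma}\label{savin}
There are $\delta_0,c,C>0$ with the following property. Let $\Sigma$ be the graph of a $\theta$-solution on $B_2$, and let $X_0\in\Sigma$ have $\rho=1$. Suppose that $1-\theta\leq\delta\leq\delta_0$ and that $|w-h|\leq\delta$ on $\Sigma\cap B_{1/2}(X_0)$. Then $\Sigma\cap B_c(X_0)$ is a graph over part of the cylinder $\{w=h\}$, with $C^3$ norm at most $C\delta$. At $X_0$,
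\begin{equation}
\lambda\geq c,\qquad|A|\leq C,\qquad|\nabla\log W|\leq C. \label{good}
\end{equation}
\end{lemma}

\begin{proof}
Rotate $X_0$ so that $x_1=r$ and $y_1=t$. Let $e=\partial_{x_1}$ if $r\geq t$, and $e=-\partial_{y_1}$ otherwise. In a box of fixed size about $X_0$ with axis $e$, we have $w_e\geq c$ and $u_e>0$. The cylinder is the graph, in the direction $-e$, of a function $g_0$ on a ball in $e^\perp$. The part of $\Sigma$ in the box stays within $C\delta$ of the cylinder, so its projection to the ball is proper. It is also an injective local diffeomorphism. So this part of $\Sigma$ is the graph of a function $g$ on the whole ball, and $|g-g_0|\leq C\delta$.

The function $g_0$ solves $f(A)=0$, and near its jets the equation is smooth and uniformly elliptic, with no term of order zero. The implicit function theorem gives a solution $g_\theta$ of (\ref{theta}) with $\|g_\theta-g_0\|_{C^5}\leq C(1-\theta)$. Apply Savin's theorem to $g-g_\theta$, and then the Schauder estimates to the linear equation it satisfies. This gives the $C^3$ bound, and with it the first two inequalities in (\ref{good}). The third follows from the Harnack inequality and the gradient estimate for $(L+V)(1/W)=0$.
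\end{proof}

\step{Step 5. Linearization at the cone.}
Let $Z_R=\{\rho\leq R,\ |z|\leq R\}$. We call a function $\psi(\rho,z)$ harmonic if it is harmonic on $\R^3\times\R$ when $\rho$ is read as the radius in $\R^3$. We use $Z_R$ for the corresponding set there too, and write
\[
\Delta\psi=\psi_{\rho\rho}+\frac2\rho\psi_\rho+\psi_{zz}.
\]

On $\mathcal C\times\R$ the matrix $\partial\sigma_k/\partial A_{ij}$ has trace $(n-k+1)\sigma_{k-1}=8\sigma_{k-1}$. It has the eigenvalue $\sigma_{k-1}$ in the two flat directions $\partial_\rho$ and $\partial_z$, so the other directions contribute $6\sigma_{k-1}$. In those directions $\kappa_i^2=(\lambda-\mu)\kappa_i+\rho^{-2}$, because $\lambda\mu=\rho^{-2}$. Therefore, for $\theta=1$ and $\varphi=\varphi(\rho,z)$, the linearized operator is
\begin{equation}
8(L+V)\varphi=\varphi_{\rho\rho}+\frac6\rho\varphi_\rho+\frac6{\rho^2}\varphi+\varphi_{zz}=\rho^{-2}\Delta(\rho^2\varphi). \label{jacobi}
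\end{equation}

\begin{lemma}\label{lin}
Let $\Sigma_j$ be graphs of $\theta_j$-solutions $u_j$ on $B_1$, with $u_j(0)=0$. Suppose that
\[
\eps_j\to0,\qquad1-\theta_j\leq\eps_j^2,\qquad|w|\leq2\eps_j\ \text{ on }\Sigma_j\cap Z_1 .
\]
Then there is a function $\psi$, harmonic in the interior of $Z_{1/2}$, such that along a subsequence
\[
\sup_{\Sigma_j\cap Z_{1/4}}\left|\frac w{\eps_j}-\psi(\rho,z)\right|\to0 .
\]
Moreover $\psi(0)=0$ and $\psi_z\geq0$, and each $(\rho,z)\in Z_{1}$ with $\rho>0$ is attained on $\Sigma_j$ for large $j$.
\end{lemma}

\begin{proof}
Put $d_j=\eps_j^{1/3}$ and let $N_0$ be a large constant. On a sphere of radius $\rho\geq N_0d_j$, the function $u_j$ increases with $s$ from a negative to a positive value. At $s=0$ and $s=1$ we have $|w|>2\eps_j$, so these values exceed $1$ in absolute value. Hence $\Sigma_j\cap Z_1\cap\{\rho\geq N_0d_j\}$ is given by
\[
s=s_*+\phi_j(\rho,z),\qquad|\phi_j|\leq C\eps_j\rho^{-3},
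\]
where $\phi_j$ is defined for all these $\rho$ and $z$, and increases with $z$. In $Z_{1/2}$, Lemma \ref{savin} with $h=0$, rescaled by $\rho$, gives the same bound for $\rho|D\phi_j|+\rho^2|D^2\phi_j|$.

By scale invariance, $\rho F_\theta(A)$ is a smooth function of $(\theta,\phi,\rho D\phi,\rho^2D^2\phi)$ near $(1,0,0,0)$. To first order, the normal displacement from $\mathcal C\times\R$ is a constant multiple of $\rho\phi$. So by (\ref{jacobi}) and Taylor's theorem, $\psi_j=\rho^3\phi_j/\eps_j$ satisfies
\[
|\psi_j|+\rho|D\psi_j|\leq C,\qquad|\Delta\psi_j|\leq C\rho^{-2}(d_j/\rho)^3\qquad\text{in }Z_{1/2}\cap\{\rho\geq N_0d_j\}.
\]
A subsequence converges, locally uniformly in $\rho>0$, to a bounded harmonic function $\psi$ with $\psi_z\geq0$. A line in $\R^4$ is removable, so $\psi$ is harmonic across the axis.

It remains to prove convergence near the axis. Fix $|z_0|\leq1/3$ and a small $\rho_1>0$. On $\{N_0d_j<\rho<\rho_1,\ |z-z_0|<1/8\}$ we compare $\pm(\psi_j-\psi)$ with
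\[
\sup_{\rho=\rho_1}|\psi_j-\psi|+C_1\Big((d_j/\rho)^{1/2}+(z-z_0)^2+\rho_1^2-\rho^2\Big).
\]
The Laplacian of this function is at most $-\frac14C_1\rho^{-2}(d_j/\rho)^{1/2}$, so it is an upper bound for a constant $C_1$ independent of $j$, $z_0$ and $\rho_1$. We evaluate at $z=z_0$. As $\rho_1$ is arbitrary,
\[
|\psi_j-\psi|\leq o(1)+C_1(d_j/\rho)^{1/2}\qquad\text{in }Z_{1/3}\cap\{\rho\geq N_0d_j\}.
\]
On $\Sigma_j$ we have $w/\eps_j=\psi_j\,\Phi(s)/(s-s_*)$, and $\Phi'(s_*)=1$. So for each $\eta\in(0,1)$ there is $N\geq N_0$ such that, for large $j$,
\begin{equation}
|w/\eps_j-\psi|\leq\eta\qquad\text{on }\Sigma_j\cap Z_{1/3}\cap\{\rho\geq Nd_j\}. \label{outer}
\end{equation}

Let $T$ be given by Lemma \ref{comp} for $\eta/N^3$. For $|z_0|\leq1/4$ put
\[
\tilde u(\xi)=\frac{u_j(Nd_j\xi)-z_0}{Nd_j}.
\]
For large $j$, uniformly in $z_0$, (\ref{outer}) gives $|N^3w-\psi(0,z_0)|<2\eta$ on the nonempty set $\partial B_1\cap\{|\tilde u|\leq T\}$. On $\partial B_1$ the function $\tilde u$ increases with $w$. Both parts of Lemma \ref{comp} therefore apply, and $|N^3w-\psi(0,z_0)|\leq6\eta$ on $\bar B_1\cap\{\tilde u=0\}$. Scaling back, $|w/\eps_j-\psi|\leq7\eta$ on $\Sigma_j\cap Z_{1/4}\cap\{\rho\leq Nd_j\}$ for large $j$. This proves the convergence. Since $0\in\Sigma_j$, it also gives $\psi(0)=0$.
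\end{proof}

Let $\Sigma$ be the graph of a $\theta$-solution on $B_R$ with $u(0)=0$. We say that $\Sigma$ is \emph{$(\eps,\eta)$-flat at scale $R$} if
\[
|w-\eps z|\leq\eta\eps\qquad\text{on }(R^{-1}\Sigma)\cap Z_1 .
\]

\begin{lemma}\label{iter}
There is $\gamma\in(0,1/8]$, and for each small $\eta>0$ there is $\eps_0>0$, with the following property. If $\Sigma$ is $(\eps,\eta)$-flat at scale $R$ and $\sqrt{1-\theta}\leq\eps\leq\eps_0$, then it is $(\eps',\eta)$-flat at scale $\gamma R$ for some $\eps'$ with
\[
\tfrac12\gamma^{-2}\eps\leq\eps'\leq2\gamma^{-2}\eps .
\]
\end{lemma}

\begin{proof}
If $\psi(\rho,z)$ is harmonic, $\psi(0)=0$ and $|\psi-z|\leq\eta$ in $Z_{1/4}$, then $p=\psi_z(0)$ satisfies
\[
|p-1|\leq C_0\eta,\qquad|\psi-pz|\leq C_0\eta\gamma^2\ \text{ in }Z_\gamma
\]
for all $\gamma\leq1/8$, with an absolute constant $C_0$. Fix $\gamma$ with $C_0\gamma\leq1/4$, and let $C_0\eta\leq1/2$. If the lemma failed, there would be counterexamples with $R=1$ and $\eps_j\to0$. Lemma \ref{lin} gives a function $\psi$ as above. For large $j$ in a subsequence we get $|w/\eps_j-pz|\leq\eta p\gamma$ on $\Sigma_j\cap Z_\gamma$. This is the conclusion, with $\eps'=p\gamma^{-2}\eps_j$.
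\end{proof}

\step{Step 6. The entire solution.}
Fix a small $\eta\leq\gamma/4$, and then a small $\eps_0$ as in Lemma \ref{iter}. Take the solutions of Lemma \ref{dir} with $\theta_j=1-j^{-8}$. Subtract their values at the origin, and call the resulting functions $u_j$ and their graphs $\Sigma_j$. For $R\leq1$ let
\[
e_j(R)=\max\big\{|w(X)|:X\in(R^{-1}\Sigma_j)\cap Z_1\big\}.
\]

We claim that $e_j(1)\to0$. Every value $z_0$ of $u_j$ is taken on $\partial B_1$, at points where $w$ has some value $h_j(z_0)$. On $\partial B_1$ the function $u_j$ is an increasing function of $w$, with slope at least $cj$. So Lemma \ref{comp}, applied to $u_j-z_0$, shows that $w-h_j(z_0)\to0$ on $\{u_j=z_0\}$, uniformly in $z_0$. At the origin this gives $h_j(0)\to0$. Since $|h_j(z_0)-h_j(0)|\leq C/j$ for $|z_0|\leq1$, the claim follows.

On the other hand, $|Du_j|\leq4j$ gives $e_j(R)\geq cj^{-3}$ for all $R$. So there is a first $R_j$ among $1,4^{-1},4^{-2},\dots$ with $e_j(R_j/4)\geq e_j(R_j)/2$. Then $\eps_j=e_j(R_j)$ satisfies $cj^{-3}\leq\eps_j\leq e_j(1)$, and Lemma \ref{lin} applies to $R_j^{-1}\Sigma_j$. By the choice of $R_j$, the limit $\psi$ is not identically zero. If $\psi_z(0)$ were zero, the nonnegative harmonic function $\psi_z$ would vanish. Then $\psi$ would be a radial harmonic function in a ball of $\R^3$, hence equal to $\psi(0)=0$. So $p=\psi_z(0)>0$. Choose a small $\tau$ with $|\psi-pz|\leq\eta p\tau/2$ in $Z_\tau$. For large $j$ in a subsequence, $\Sigma_j$ is $(p\tau^{-2}\eps_j,\eta)$-flat at scale $\tau R_j$, and $p\tau^{-2}\eps_j\geq\sqrt{1-\theta_j}$.

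Now apply Lemma \ref{iter} repeatedly. The parameter $\eps$ grows at each step. Stop at the last scale where it is at most $\eps_0$, and dilate so that this scale becomes $1$. We keep the names $u_j$ and $\Sigma_j$. There are then numbers $i_j\to\infty$ such that, for $0\leq i\leq i_j$, the graph $\Sigma_j$ is $(\eps_{j,i},\eta)$-flat at scale $\gamma^{-i}$, with
\begin{equation}
\eps_0(\gamma^2/2)^{i+1}\leq\eps_{j,i}\leq\eps_0(2\gamma^2)^i. \label{scales}
\end{equation}

We first bound the height. Let $R=\gamma^{-i}$. At a point of $\Sigma_j\cap Z_R$ with $|z|=R$ we have $|w|\geq\eps_{j,i}R^3/2\geq cR^{1/2}$, and so $\rho\geq cR^{1/6}$. As $u_j(0)=0$, it follows that $|u_j|<R$ in the ball of radius $cR^{1/6}$. Thus
\begin{equation}
|u_j|\leq C(1+\rho)^6 \label{height}
\end{equation}
on balls that exhaust $\R^n$.

Next we bound the curvature outside $B_1$. Fix $K>3$, let $j$ be large, and take $X\in\Sigma_j$ with $1\leq\rho\leq K$. Let $R=\gamma^{-i}$ be the least scale with $X\in Z_{R/2}$. Then $1\leq i\leq i_j$ by (\ref{height}). Dilate by $1/R$ for the moment, and write $\eps=\eps_{j,i}$. At $X$ either $\rho\geq\gamma/2$, or else $|z|\geq\gamma/2$ and so $|w|\geq\eps\gamma/4$. In both cases $\eps\leq C\rho^3$. On $\Sigma_j\cap B_{\rho/2}(X)$ we therefore have
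\[
|w-w(X)|\leq2\eta\eps+\eps\rho\leq C\big(\eta+\eps_0^{1/3}\big)\rho^3,
\]
where $\rho$ is evaluated at $X$, and $C$ does not depend on $\eta$ or $\eps_0$. We choose $\eta$ and $\eps_0$ so that $C(\eta+\eps_0^{1/3})\leq\delta_0$. Lemma \ref{savin} now gives, after undoing the dilation,
\begin{equation}
\lambda\geq c/\rho,\qquad|A|+|\nabla\log W|\leq C/\rho\qquad\text{on }\Sigma_j\cap\{1\leq\rho\leq K\}. \label{outside}
\end{equation}

It follows that $W$ is bounded on $\{2\leq\rho\leq K-1\}$, independently of $j$. Suppose instead that $W(X_j)\to\infty$ at points $X_j\in\Sigma_j$ there, and follow the curve of steepest ascent from $X_j$ at unit speed. Its horizontal speed is $1/W$. By (\ref{outside}), over any fixed length $W$ remains large, so the curve stays in $\{1\leq\rho\leq K\}$ and rises by almost that length. This contradicts (\ref{height}).

By Lemma \ref{max} in $B_2$, together with (\ref{AH}), the bounds extend to the center. So on every fixed ball, for large $j$,
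\[
W\leq C,\qquad|A|\leq C,\qquad\lambda\geq c>0 .
\]
The second fundamental forms thus stay in a compact set on which $f$ is smooth with positive definite derivative. The concave equations (\ref{theta}) are therefore uniformly elliptic along the $u_j$, even as $\theta_j\to1$. By the Evans--Krylov theorem \cite[Theorem 17.14]{GT} and the Schauder estimates, a subsequence converges locally smoothly to a function $u$ on $\R^n$ with $f(A)=0$ and $\lambda>0$.

The graph of $u$ solves (\ref{eq}), with $A\in\partial\Gamma_k$ of rank at least $k+2$. So it is elliptic, also after variables are added, and hence analytic. It has polynomial growth by (\ref{height}), and (\ref{scales}) gives the last assertion of Theorem \ref{fol}. By the Gauss equation, at every point there is a plane of sectional curvature $\lambda^2>0$, and the scalar curvature is $2\sigma_2(A)$. This proves Theorems \ref{main} and \ref{fol} and Corollary \ref{scalar}. \qed

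\begin{example}
For $k=2$ we have $E_2=3(\ell^2-4\ell+2)$ and $E_1=4-3\ell$. The scalar-flat graph over $\R^9=\R^5\times\R^4$ is asymptotic to the cylinder
\[
|x|^2=(2-\sqrt2)\,|y|^2 .
\]
\end{example}

\begin{remark}
Since $1/W$ is a positive solution of the linearized equation, these graphs are stable in the sense of \cite{ACE}.
\end{remark}

\end{document}
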